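\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}

\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

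\begin{document}
\title{Filtrations and the best constant in uniform K-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sz\'ekelyhidi proved that on a cscK manifold with finite automorphism group, filtrations of positive norm have positive Futaki invariant. We give a sharp quantitative form of this result. It rests on a Sobolev inequality for the Futaki invariant, whose best constant we compute on every klt variety in terms of normalized volumes. The stability threshold of a cscK manifold in the critical norm either equals this constant, or is smaller and attained. Both cases occur. In particular we find the threshold exactly for all smooth hypersurfaces of large degree.
\end{abstract}

\section{Introduction}
Let $X$ be a projective manifold of dimension $n\geq2$, with an ample line bundle $L$. The Yau-Tian-Donaldson problem is to detect a constant scalar curvature K\"ahler (cscK) metric in $c_1(L)$ from the Futaki invariants of degenerations of $(X,L)$. Sz\'ekelyhidi~\cite{Sz15} extended the Futaki invariant from test-configurations to filtrations $\chi$ of the homogeneous coordinate ring. Strengthening a theorem of Stoppa~\cite{Sto}, he proved that $\Fut(\chi)>0$ if there is a cscK metric, the automorphism group of $(X,L)$ is finite (modulo scalars), and $\chi$ has positive norm. In this paper we ask how large $\Fut(\chi)$ has to be.

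A filtration determines a convex function $G$ on an Okounkov body of $(X,L)$, whose volume is $a_0=L^n/n!$. We write $\Vert\chi\Vert_q$ for the $L^q$ norm of $G$ minus its average. Under the hypotheses above, the results of Berman-Darvas-Lu~\cite{BDL20} and Boucksom-Hisamoto-Jonsson~\cite{BHJ19} give $\Fut(\chi)\geq c\Vert\chi\Vert_1$ for some non-explicit $c>0$. This is uniform K-stability in the sense of~\cite{Der,BHJ17}. Boucksom-Jonsson~\cite{BJ25} obtained such a bound in the presence of automorphisms. Trusiani~\cite{Tru}, building on work of Li~\cite{Li22}, proved that conversely uniform K-stability gives a cscK metric; see also \cite{BJ25,DZ}. On the other hand no bound by $\Vert\chi\Vert_q$ is possible when $q$ exceeds
\[ p=\frac{n}{n-1}, \]
which is the exponent suggested in Sz\'ekelyhidi's thesis~\cite{Sz06} (see also~\cite{BHJ17}). So the natural quantity to study is
\[ \delta(X,L)=\inf_{\Vert\chi\Vert_p>0}\frac{a_0\,\Fut(\chi)}{\Vert\chi\Vert_p}. \]
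Our main result, proved in Section~\ref{sec:best}, compares it with the constant
\[ S_n=\frac{\Pi^{1/p}}{2(n-1)!},\qquad\text{where }\ \Pi=(p+1)(p+2)\cdots(p+n). \]

\begin{thmA}
Let $(X,L)$ be a polarized manifold with finite automorphism group and a cscK metric in $c_1(L)$.
\begin{enumerate}
\item We have $0<\delta(X,L)\leq S_n$.
\item If $\delta(X,L)<S_n$, then the infimum is attained in the completion of the space of test-configurations, that is, by a non-Archimedean potential of finite energy. The strict inequality holds if $K_X\cdot L^{n-1}<0$, and also if $K_X\cdot L^{n-1}=0$ and $n\geq3$.
\item There is a number $\lambda_n$, depending only on $n$, with the following property. If $L$ is numerically a positive multiple of $K_X$, and the Seshadri constant of $K_X$ is at least $\lambda_n$ at every point, then $\delta(X,L)=S_n$, and the infimum is not attained.
\end{enumerate}
\end{thmA}

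Part (3) applies to every smooth hypersurface of degree at least $\lambda_n+n+2$. By Hwang-To~\cite{HT} it also applies to compact ball quotients of large injectivity radius. For instance, on a smooth surface of large degree in $\mathbf{P}^3$ every filtration satisfies
\[ a_0\,\Fut(\chi)\geq\sqrt3\,\Vert\chi\Vert_2 \]
in the norm used in \cite{Sz15}, and $\sqrt3$ cannot be increased. Part (2) is modeled on Aubin's theorem on the Yamabe problem~\cite{Aub}. We do not decide which alternative holds for the remaining manifolds, and we do not show that the minimizer in (2) comes from a filtration.

Theorem A is deduced from an algebraic inequality which needs no stability hypothesis and allows singularities. For a klt variety $X$ define
\[ \theta=\theta(X)=\inf\ \lct(\fa)\,e(\fa)^{1/n}, \]
where $\fa$ runs over all ideals cosupported at a closed point, and $e$ is the multiplicity. By Liu~\cite{Liu}, $\theta^n$ is the infimum over the points of $X$ of Li's normalized volume~\cite{Li18}. It is positive by \cite[Theorem D]{BlJ}, and $\theta=n$ for smooth $X$ by de Fernex-Ein-Musta\c{t}\u{a}~\cite{dFEM}. We also use the Lorentz norm $\Vert\chi\Vert_{p,1}\geq\Vert\chi\Vert_p$, defined in Section~\ref{sec:filt}.

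\begin{thmB}
Let $(X,L)$ be a polarized klt variety, and put
\[ S=\frac{\theta\,\Pi^{1/p}}{2\,n!},\qquad S'=\frac{n\theta}{2\,(n!)^{1/n}}. \]
There is a constant $C$ such that every filtration $\chi$ satisfies
\[ a_0\,\Fut(\chi)+C\Vert\chi\Vert_1\geq\max\big\{S\Vert\chi\Vert_p,\ S'\Vert\chi\Vert_{p,1}\big\}. \]
Neither $S$ nor $S'$ can be increased, whatever the value of $C$.
\end{thmB}

For smooth $X$ we have $S=S_n$. The Lorentz norm is the strongest rearrangement invariant norm for which such an inequality can hold (Remark~\ref{rem:lorentz}). The exponent $p$ is known from the toric case~\cite{Sz06}, and from the theorem of Di Nezza-Guedj-Lu~\cite{DGL} that K\"ahler potentials of finite entropy have finite $p$-energy. The positivity in Theorem A is an algebraic counterpart of their theorem, and our main concern is the constants. Theorem B has the same form as the optimal Sobolev inequalities on compact Riemannian manifolds, due to Hebey-Vaugon~\cite{HV} and Druet~\cite{Dru}.

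The proof follows the classical route from isoperimetric to Sobolev inequalities. The key step, in Section~\ref{sec:iso}, is an isoperimetric inequality for linear series. If base conditions decrease the volume of $L$ by a small amount $v$, then their ``perimeter'', defined using log discrepancies, is at least $\theta v^{(n-1)/n}$, with no error term. In Section~\ref{sec:coarea} we relate the perimeter to the Futaki invariant, by slicing a test-configuration as in Ross-Thomas~\cite{RT}, and Theorem B follows in Section~\ref{sec:sob}. Finally, in Section~\ref{sec:aut} we prove a lower bound in the Lorentz norm for cscK manifolds with arbitrary automorphism group.

\section{Filtrations and the Futaki invariant}\label{sec:filt}
Throughout, $X$ is a complex projective klt variety of dimension $n\geq2$, and $V=L^n$. We write $R_k=H^0(X,L^k)$, and as in \cite{Sz15} we assume that $R=\bigoplus R_k$ is generated by $R_1$. The log discrepancy of a prime divisor $E$ over $X$ is $A(E)$. For an ideal $\fa$, we write $\dv\fa$ for the divisor that it cuts out on a sufficiently high birational model. Pullbacks are omitted from the notation. Minima of divisors are taken valuation by valuation, so that $\min\{\dv\fa,\dv\fb\}=\dv(\fa+\fb)$.

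\subsection{Norms of filtrations}
A filtration $\chi$ is an exhaustive, multiplicative chain of finite dimensional graded subspaces $\mathbf{C}=F_0R\subset F_1R\subset\ldots$. The weight $\wt(f)$ of $f\in R_k$ is the least $i$ with $f\in F_iR_k$. We will freely shift the weights on $R_k$ by $ck$ with $c\in\mathbf{Q}$, which changes none of the invariants below.

Let $\Delta$ be an Okounkov body of $(X,L)$, with Lebesgue measure $\mu$. Let $G$ be the convex transform of $\chi$, a bounded lower semicontinuous convex function on $\Delta$ (see \cite{BC,WN,Sz15}). It depends only on the weights in sufficiently divisible degrees, and it increases when they do. The measure $G_*\mu$ is the limit of $k^{-n}\sum\delta_{\lambda/k}$, where $\lambda$ runs over the weights on $R_k$, and $\inf G$ is the limit of the smallest $\lambda/k$. If $s>\inf G$ and $\fb_{s,k}$ is the base ideal of $F_{\lfloor sk\rfloor}R_k$, then Fujita approximation (see Boucksom's appendix to~\cite{Sz15}) gives
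\begin{equation}\label{eq:fujita}
v(s):=n!\,\mu\{G>s\}=V-\lim_{k\to\infty}\Big(L-\frac1k\dv\fb_{s,k}\Big)^n .
\end{equation}

The Lorentz norm of a function $f$ on $\Delta$ is
\[ \Vert f\Vert_{p,1}=\int_0^\infty\mu\{|f|>t\}^{1/p}\,dt\ \geq\ \Vert f\Vert_p. \]
A norm of $\chi$ always means that norm of $G-\overline G$, where $\overline G$ is the average of $G$. We also put $J(\chi)=\int_\Delta(G-\inf G)\,d\mu$. The following is a version of a lemma in~\cite{BHJ17}.

\begin{lem}\label{lem:J}
We have $\frac12\Vert\chi\Vert_1\leq J(\chi)\leq4^{n+1}\Vert\chi\Vert_1$.
\end{lem}
\begin{proof}
Assume that $\inf G=0$. The first bound is the triangle inequality. The set $\{G\leq2\overline G\}$ has measure at least $a_0/2$. Shrinking it by a factor of $4$ towards a minimum of $G$, we get a set of measure at least $4^{-n}a_0/2$ on which $G\leq\overline G/2$. Hence $\Vert\chi\Vert_1\geq4^{-n-1}a_0\overline G$.
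\end{proof}

\subsection{Test-configurations}
Our test-configurations $(\cX,\cL)\to\mathbf{C}$ carry a relatively ample $\mathbf{Q}$-line bundle extending $L$. If $\tau$ is the coordinate on $\mathbf{C}$, the associated filtration is given in divisible degrees by $H^0(\cX,\cL^k)=\bigoplus_i\tau^iF_iR_k$. Write $\dim R_k=a_0k^n+a_1k^{n-1}+\ldots$, and let the sum of the weights on $R_k$ be $-b_0k^{n+1}-b_1k^n-\ldots$. The Futaki invariant~\cite{Don02} is $(a_1b_0-a_0b_1)/a_0^2$.

For any filtration $\chi$, the filtration on $R_k$ generates a test-configuration $\chi^{(k)}$, and by definition
\[ \Fut(\chi)=\liminf_{k\to\infty}\Fut(\chi^{(k)}). \]
In degrees divisible by $k$, the weights of $\chi^{(k)}$ are at least those of $\chi$, and at most a fixed multiple of the degree. Its convex transform $G^{(k)}$ converges boundedly to $G$ on the interior of $\Delta$ (see \cite[Section 5]{Sz15}).

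Let us call a test-configuration \emph{reduced} if $\cX$ is normal and its central fiber is reduced.

\begin{lem}\label{lem:reduce}
Let $c,c'\in\mathbf{R}$, and let $\Vert\cdot\Vert$ be $\Vert\cdot\Vert_p$ or $\Vert\cdot\Vert_{p,1}$. The inequality $a_0\Fut\geq c\Vert\cdot\Vert+c'\Vert\cdot\Vert_1$ holds for all filtrations if and only if it holds for all reduced test-configurations.
\end{lem}
\begin{proof}
The normalized base change of a test-configuration, of sufficiently divisible degree $d$, is reduced. Its convex transform is $dG$, and its Futaki invariant is at most $d$ times the original one \cite[Sections 3 and 7]{BHJ17}. So the inequality passes from reduced test-configurations to each $\chi^{(k)}$, and then to $\chi$ by bounded convergence. Conversely, a test-configuration defines a filtration $\chi$, and up to a shift it equals $\chi^{(k)}$ for all sufficiently divisible $k$. This filtration has the same norms, and its Futaki invariant is no larger.
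\end{proof}

Take a reduced test-configuration, compactify it trivially over $\mathbf{P}^1$, and normalize it by $\inf G=0$. On a model dominating $\cX$ and $X\times\mathbf{P}^1$ we have $\cL=L-\cD$. Here $\cD$ is effective, lies over $0$, and does not contain the strict transform of $X\times\{0\}$. For each component $E_i$ of the central fiber of $\cX$ put
\[ m_i=E_i\cdot\cL^n,\qquad f_i=\ord_{E_i}\cD, \]
and let $A_i\geq0$ be the log discrepancy of $E_i$ for the pair $(X\times\mathbf{P}^1,X\times\{0\})$. Then $\sum m_i=V$. We define
\[ H=\sum_im_iA_i, \]
which is $V$ times the non-Archimedean entropy of~\cite{BHJ17}. The Riemann-Roch theorem on the total space gives $n!J=-\cL^{n+1}/(n+1)$, and the formula of Wang and Odaka (see \cite[Section 3]{BHJ17})
\begin{equation}\label{eq:intersection}
2V\,\Fut=H+K_X\cdot\cL^n-\sigma\,n!J,\qquad\text{where }\ \sigma=-\frac{nK_X\cdot L^{n-1}}{V}.
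\end{equation}
We need two standard consequences.

\begin{lem}\label{lem:entropy}
There is a constant $C=C(X,L)$ such that
\[ \Big|a_0\Fut-\frac{H}{2\,n!}\Big|\leq CJ. \]
If $L\equiv mK_X$ with $m>0$, then $a_0\Fut\geq\dfrac{H}{2\,n!}+\dfrac{J}{2mn}$.
\end{lem}
\begin{proof}
Let $e_j=\cD\cdot\cL^j\cdot L^{n-j}\geq0$. Then $\sum_{j=0}^ne_j=(n+1)!J$, and
\[ K_X\cdot\cL^n=-\sum_{j<n}K_X\cdot\cD\cdot\cL^j\cdot L^{n-1-j}. \]
Choosing $C$ so that $CL\pm K_X$ are nef gives the first claim. If $L\equiv mK_X$, then \eqref{eq:intersection} becomes $2V\Fut=H+(e_n-n!J)/m$. We have $0=e_0\leq e_1\leq\ldots\leq e_n$ by the Hodge index theorem, so $ne_n\geq(n+1)!J$. Thus $e_n-n!J\geq n!J/n$.
\end{proof}

\section{Examples}\label{sec:ex}
Let $\fa$ be an ideal cosupported at a point, whose normalized blowup has a single exceptional divisor $E$. Write $\dv\fa=mE$ on this blowup, and $\nu=-(-E)^n$. The basic case is the maximal ideal of a smooth point, where $A(E)=n$ and $\nu=1$. Every Koll\'ar component arises in this way, so by Li-Xu~\cite{LX} the infimum of $A(E)\nu^{1/n}$ over all such $E$ is $\theta$.

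The normalized blowup of $\fa+(\tau^m)$ in $X\times\mathbf{C}$ is a base change of the deformation to the normal cone. It has one exceptional divisor $E_1$, with valuation $\sum h_j\tau^j\mapsto\min_j(\ord_Eh_j+j)$ (see \cite[Section 4]{BHJ17}). So for small rational $\epsilon>0$, the polarization $L-\epsilon E_1$ defines a reduced test-configuration $\chi_\epsilon$, with $A_1=A(E)$. Its weights on $R_k$ are $\wt(f)=(k\epsilon-\ord_Ef)_+$, and therefore $v(s)=\nu(\epsilon-s)_+^n$. Since $E_1$ lies over a point, $K_X\cdot\cL^n=0$ and $\epsilon m_1=(n+1)!J=\nu\epsilon^{n+1}$. We obtain
\begin{equation}\label{eq:example}
\begin{gathered}
a_0\Fut(\chi_\epsilon)=\frac{\nu}{2\,n!}\Big(A(E)\epsilon^n-\frac{\sigma\epsilon^{n+1}}{n+1}\Big),\\
\Vert G\Vert_p=\Big(\frac{\nu}{\Pi}\Big)^{1/p}\epsilon^n,\qquad
\Vert G\Vert_{p,1}=\Big(\frac{\nu}{n!}\Big)^{1/p}\frac{\epsilon^n}{n}.
\end{gathered}
\end{equation}
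Both $\overline G$ and $\Vert\chi_\epsilon\Vert_1$ are of order $\epsilon^{n+1}$. Letting $\epsilon\to0$ and using Lemma~\ref{lem:reduce}, we see that the constants $S$ and $S'$ in Theorem B cannot be increased.

\begin{lem}\label{lem:upper}
If $X$ is smooth, then $\delta(X,L)\leq S_n$. The inequality is strict if $\sigma>0$, or if $\sigma=0$ and $n\geq3$.
\end{lem}
\begin{proof}
For the blowup of a point, \eqref{eq:example} gives
\[ a_0\Fut(\chi_\epsilon)=S_n\Vert G\Vert_p\Big(1-\frac{\sigma\epsilon}{n(n+1)}\Big). \]
By convexity of $x\mapsto|x|^p$, there are $c,C>0$ such that for small $\epsilon$
\[ \Vert\chi_\epsilon\Vert_p^p\geq\Vert G\Vert_p^p-p\overline G\int_\Delta G^{p-1}d\mu+\overline G^{\,p}\mu\{G=0\}
\geq\Vert G\Vert_p^p\,(1-C\epsilon^n+c\epsilon^p). \]
All the claims follow, since $n>1$, and $p<n$ when $n\geq3$.
\end{proof}

\begin{rem}\label{rem:lorentz}
Suppose that a rearrangement invariant function norm $\Vert\cdot\Vert$ on $\Delta$ satisfies $\Vert\chi\Vert\leq C\Fut(\chi)+C'\Vert\chi\Vert_1$ for all $\chi$, with $C>0$. For $\chi_\epsilon$ we have $G-\overline G\geq\epsilon/4$ on a set whose measure is a fixed multiple of $\epsilon^n$. It follows that $\Vert\mathbf{1}_U\Vert\leq C''\mu(U)^{1/p}$ for all measurable $U$. Integrating over level sets gives $\Vert\cdot\Vert\leq C''\Vert\cdot\Vert_{p,1}$.
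\end{rem}

\section{An isoperimetric inequality}\label{sec:iso}
Let $D=c\dv\fa$ on a log resolution $Y$ of a non-zero ideal $\fa$, with $c>0$ rational, and suppose that $P=L-D$ is nef. We define
\[ v(D)=V-P^n,\qquad \Per(D)=\sum_{E}A(E)\,P^{n-1}\cdot E,\qquad \lct(D)=\min_E\frac{A(E)}{\ord_ED}, \]
where $E$ runs over the components of $D$. None of these depend on $Y$.

Recall that $P_1^n\leq P_2^n$ if $P_1,P_2$ are nef and $P_2-P_1$ is effective. In particular if $D\ne0$ then $v(D)>0$, since $D$ dominates a small multiple of $\dv\fm_x$ for some point $x$.

\begin{thm}\label{thm:iso}
There is a $v_0\in(0,V/2]$, such that if $0<v=v(D)\leq v_0$, then
\[ \lct(D)\geq\theta v^{-1/n},\qquad \Per(D)\geq v\,\min\big\{\lct(D),\,5\theta v^{-1/n}\big\}. \]
In particular $\Per(D)\geq\theta v^{1/p}$. If $X$ is smooth and the Seshadri constants of $L$ are all at least $\lambda\in\mathbf{Q}_{>0}$, then we can take $v_0=v_n\lambda^n$, where $v_n$ depends only on $n$.
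\end{thm}

On a manifold, equality holds for small multiples of $\dv\fm_x$. The idea of the proof is that $D$ is very singular only along a subscheme of bounded length, while the rest of $D$ has large perimeter compared with the volume that it removes. We first need a lemma.

\begin{lem}\label{lem:sesh}
Let $L$ be an ample $\mathbf{Q}$-line bundle whose Seshadri constants are all at least $1$, and let $I$ be an ideal of colength at most $\ell$.
\begin{enumerate}
\item If $t>\ell$ is rational, then the sections of $L^{tm}$ surject onto $L^{tm}\otimes\cO/I^m$ for sufficiently large and divisible $m$.
\item If $\fc\supset I^q$, then $q\ell L-\dv\fc$ is nef.
\end{enumerate}
\end{lem}
\begin{proof}
We have $I\supset\fm=\prod\fm_x^{\ell_x}$, where $\ell_x$ is the colength of $I$ at $x$. On the blowup of $\fm$, the class $\ell L-\dv\fm$ is nef, so $tL-\dv\fm$ is ample. For large divisible $m$ it follows that $H^1(\fm^m\otimes L^{tm})=0$, and that the sections of $\fm^m\otimes L^{tm}$ generate the pullback of $\fm^m$ (see \cite[Lemma 5.4.24]{Laz}). The vanishing gives (1). Since $\fc^m\supset\fm^{qm}$, the two properties together show that the sections of $\fc^m\otimes L^{tqm}$ generate the pullback of $\fc^m$ to a resolution. So $tqL-\dv\fc$ is nef, and we let $t\to\ell$.
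\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
We use a finite map $\pi:X\to W$ to a smooth variety, with $L=\pi^*L_W$. In general we take a linear projection to $W=\mathbf{P}^n$. For the last statement we take the identity instead, and we divide $L$ and $D$ by $\lambda$, which does not affect the inequalities. In both cases the Seshadri constants of $L$ and $L_W$ are at least $1$.

The ramification divisor $K_X-\pi^*K_W$ is $\mathbf{Q}$-Cartier and $X$ is klt, so there is a $C_0\geq 1$ such that
\begin{equation}\label{eq:ram}
A(E)+\ord_E(K_X-\pi^*K_W)\leq C_0A(E)
\end{equation}
for all $E$. Put $M=10C_0\theta(1+n2^n)$, and let $\ell$ be the least integer larger than $(2M)^n$. Choose $\ell'\geq\ell$ so that ideals of colength at most $\ell$ on $W$ pull back to ideals of colength at most $\ell'$. We take $v_0\leq1/2$ so small that $Mv_0^{-1/n}\geq4\ell'$. When $\pi$ is the identity we can use $C_0=1$ and $\ell'=\ell$, so $v_0$ depends only on $n$. Given $D$, fix an integer $t$ with
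\[ Mv^{-1/n}\leq t\leq2Mv^{-1/n}. \]

We first find an ideal $\fj$ on $X$, of colength at most $\ell'$, such that
\begin{equation}\label{eq:j}
\ord_E\fj\geq t\ord_ED-C_0A(E)\quad\text{for all }E.
\end{equation}
For divisible $k$, let $U_k\subset H^0(W,L_W^k)$ consist of the sections whose pullbacks vanish along $kD$. This is a graded linear series. Since $P$ is nef, its codimension is at most
\[ h^0(X,L^k)-h^0(Y,kP)=vk^n/n!+o(k^n). \]
In particular $U_k\neq0$ for large $k$. Let $\fj_W$ be the asymptotic multiplier ideal of this series with coefficient $t$. By the subadditivity theorem of Demailly-Ein-Lazarsfeld \cite[Chapters 9 and 11]{Laz}, the base ideal of $U_{tq}$ is contained in $\fj_W^q$ for divisible $q$.

Suppose that the colength of $\fj_W$ is at least $\ell$, possibly infinite. Then $\fj_W$ is contained in an ideal $I$ of colength exactly $\ell$. By Lemma~\ref{lem:sesh}(1), the codimension of $U_{tq}$ is at least the colength of $I^q$, which is $e(I)q^n/n!+o(q^n)$. On a smooth variety the multiplicity is at least the colength, so
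\[ \ell\leq e(I)\leq t^nv\leq(2M)^n, \]
a contradiction. Hence $\fj=\fj_W\cO_X$ has colength at most $\ell'$. The restriction of $\ord_E$ to $W$ is a multiple of a divisorial valuation, and its log discrepancy is the left side of \eqref{eq:ram}, as in \cite[Proposition 5.20]{KM}. So \eqref{eq:j} follows from the definition of multiplier ideals.

Passing to a higher resolution, we now define
\[ D'=\min\Big\{D,\frac2t\dv\fj\Big\},\qquad P'=L-D'. \]
For divisible $k$ we have $kD'=\dv\fc$, where $\fc=\fa^{ck}+\fj^{2k/t}$ has finite colength. Since $t\geq4\ell'$, Lemma~\ref{lem:sesh}(2) shows that $L-2D'$ is nef. Therefore $P'-\frac12L$ is nef, and $P^n\leq P'^n\leq V$. If $\ord_ED'<\ord_ED$, then $\ord_E\fj<\frac t2\ord_ED$, and \eqref{eq:j} gives
\begin{equation}\label{eq:good}
A(E)\geq\frac{t}{2C_0}\ord_ED\geq(1+n2^n)\,5\theta v^{-1/n}\ord_ED .
\end{equation}
Any other component $E$ of $D$ has $\ord_ED=\ord_ED'$, and so lies over a point $x$. Since $e(\fc_x)\leq k^n(V-P'^n)\leq k^nv$, the definition of $\theta$ gives $A(E)\geq\theta v^{-1/n}\ord_ED$. This proves the bound on $\lct(D)$.

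To bound the perimeter, write $v=P^{n-1}\cdot D+w$, where
\[ w=V-L\cdot P^{n-1}=\sum_{j=0}^{n-2}L^{n-1-j}\cdot P^j\cdot D . \]
The divisor $D-D'$ is effective, $P'-\frac12L$ is nef, and $L$ is trivial on $D'$. Therefore
\[ P'^n-P^n=\sum_{j=0}^{n-1}P'^{\,n-1-j}\cdot P^j\cdot(D-D')\geq2^{1-n}w. \]
Put $\alpha=(P^n)^{1/n}$ and $\beta=(P'^n)^{1/n}$, so that $(\alpha/\beta)^{n-1}\geq1/2$. The Khovanskii-Teissier inequality gives
\begin{equation}\label{eq:KT}
P^{n-1}\cdot(D-D')\geq\alpha^{n-1}(\beta-\alpha)\geq\frac{\beta^n-\alpha^n}{2n}\geq\frac{w}{n2^n}.
\end{equation}
Let $\kappa=\min\{\lct(D),5\theta v^{-1/n}\}$. By \eqref{eq:good} and the definition of $\lct(D)$, every component of $D$ satisfies
\[ A(E)\geq\kappa\ord_ED+n2^n\kappa\ord_E(D-D'). \]
We multiply by $P^{n-1}\cdot E\geq0$ and sum over $E$. Using \eqref{eq:KT} we get $\Per(D)\geq\kappa(P^{n-1}\cdot D+w)=\kappa v$.
\end{proof}

\section{A coarea inequality}\label{sec:coarea}
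Fix a reduced test-configuration with $\inf G=0$. Choose $k$ so divisible that the section ring of $\cL^k$ is generated in degree one over $\mathbf{C}[\tau]$. Let $\fa_j$ be the base ideal of $F_jR_k$, choose $N$ with $F_NR_k=R_k$, and put $s_j=j/k$. Writing $\Theta$ for the fiber over $0$, we have
\begin{equation}\label{eq:flag}
\cD=\min_{0\leq j\leq N}\Big\{\frac1k\dv\fa_j+s_j\Theta\Big\}.
\end{equation}

For rational $s\geq0$ and sufficiently divisible $l$, the base ideal $\fb_{s,lk}$ is the sum of the products $\fa_{j_1}\cdots\fa_{j_l}$ with $j_1+\ldots+j_l\leq lks$. Put $D_s=\frac1{lk}\dv\fb_{s,lk}$. Then for every $E$, the function $s\mapsto\ord_ED_s$ is the convex envelope of $s_j\mapsto\frac1k\ord_E\fa_j$, extended by zero for $s\geq s_N$. In particular $D_s$ does not depend on $l$, it is convex and non-increasing in $s$, and it is affine on each $[s_{j-1},s_j]$. So we can define $D_s$ for all real $s\geq0$ on one log resolution $Y$. The divisors $P_s=L-D_s$ are nef, and by \eqref{eq:fujita} we have $v(D_s)=v(s)$ for $s>0$.

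\begin{prop}\label{prop:coarea}
For any $\Lambda\geq0$ and rational $T>0$ we have
\begin{equation}\label{eq:coarea}
\sum_im_i(A_i-\Lambda)_+\geq n\int_T^\infty\Per(D_s)\,ds-\Lambda v(T).
\end{equation}
In particular $H\geq n\int_0^\infty\Per(D_s)\,ds$. In addition $f_i\leq T+A_i/\lct(D_T)$ for all $i$, where $\lct(0)=\infty$.
\end{prop}
\begin{proof}
Increasing $k$ and $N$, we can assume that $T=s_h$ with $1\leq h\leq N$. Let $B_j=k(D_{s_{j-1}}-D_{s_j})$, so that $B_1\geq\ldots\geq B_N\geq0$. Choose a normal model $\cY\to Y\times\mathbf{P}^1$, an isomorphism away from $\Theta$, which dominates $\cX$ and principalizes the ideals defining the divisors $\min\{B_j,\Theta\}$. Then the effective $\mathbf{Q}$-Cartier divisors
\[ C_j=\Theta-\min\{B_j,\Theta\}\quad\text{and}\quad B_j-\min\{B_j,\Theta\} \]
have disjoint supports. Define
\[ \cL_j=L-\min_{i\geq j}\{D_{s_i}+s_i\Theta\}=L-s_j\Theta-\frac1k\sum_{i>j}\min\{B_i,\Theta\}. \]
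Each $\cL_j$ is nef on the fibers, being a maximum of such divisors, and $\cL_{j-1}-\cL_j=C_j/k$. Passing to convex envelopes does not change the minimum in \eqref{eq:flag}, so $\cL_0=\cL$. Near the support of $C_j$ we have $B_i\leq\Theta$ for $i\geq j$, and therefore
\begin{equation}\label{eq:near}
\cL_j=P_{s_j}-s_j\Theta,\qquad\cL_{j-1}=P_{s_{j-1}}-s_{j-1}\Theta\qquad\text{near }C_j.
\end{equation}

Let $E\subset Y$ be a component of $D_0$. Write the pullback of $E\times\mathbf{P}^1$ to $\cY$ as $\widetilde E+\Gamma_E$, where $\widetilde E$ is the strict transform. Since $C_j$ pushes forward to $Y\times\{0\}$, we have
\[ (\widetilde E+\Gamma_E)\cdot C_j\cdot P_s^{n-1}=E\cdot P_s^{n-1}. \]
If $\ord_EB_j>0$, then $\widetilde E$ is disjoint from $C_j$. Otherwise $C_j=\Theta$ over the generic point of $E$, and so $\widetilde E\cdot C_j\cdot P_s^{n-1}=E\cdot P_s^{n-1}$. By convexity, the first case occurs exactly when $E$ is a component of $D_s$ for $s_{j-1}<s<s_j$. Now \eqref{eq:near} gives
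\[ \Gamma_E\cdot(\cL_{j-1}^n-\cL_j^n)=n\int_{s_{j-1}}^{s_j}\Gamma_E\cdot C_j\cdot P_s^{n-1}\,ds, \]
and $\Gamma_E\cdot\cL_N^n=0$ because $\Gamma_E$ maps into $E$. Summing over $j>h$ and over $E$, we find
\begin{equation}\label{eq:sum}
\sum_EA(E)\,\Gamma_E\cdot\cL_h^n=n\int_T^\infty\Per(D_s)\,ds .
\end{equation}

For a component $F$ of the central fiber of $\cY$, let $A_F$ be its log discrepancy for $(X\times\mathbf{P}^1,X\times\{0\})$. On $Y\times\mathbf{P}^1$, the divisor $\Theta$, the components of $D_0$ and the exceptional divisors of $Y\to X$ have simple normal crossings, so they form a log canonical pair. It follows that
\begin{equation}\label{eq:AF}
A_F\geq\sum_EA(E)\ord_F\Gamma_E .
\end{equation}
In particular $A_F\geq\lct(D_T)\ord_FD_T$ if $D_T\ne0$. Since $\cD\leq D_T+T\Theta$, this gives the bound on $f_i$.

Finally put $m_F=F\cdot\cL^n$ and $m_F'=F\cdot\cL_h^n$. Note that $m_F=0$ unless $F$ is one of the $E_i$. The divisor $\cL-\cL_h$ is effective and supported on $C_h$, so $m'_F\leq m_F$ if $F$ is not contained in $C_h$. If $F$ is contained in $C_h$, then \eqref{eq:near} gives $m'_F=F\cdot P_T^n$. This vanishes, except for the strict transform $F_0$ of $Y\times\{0\}$, where it equals $V-v(T)$. Since $\Theta\cdot\cL_h^n=V$, we get $\sum_{F\neq F_0}m_F'\leq v(T)$. Using $A_{F_0}=0$, we conclude that
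\[ \sum_Fm_F(A_F-\Lambda)_+\geq\sum_{F\ne F_0}m_F'(A_F-\Lambda)\geq\sum_Fm'_FA_F-\Lambda v(T). \]
Together with \eqref{eq:AF} and \eqref{eq:sum}, this proves \eqref{eq:coarea}.
\end{proof}

\section{The Sobolev inequality}\label{sec:sob}
In this section we prove Theorem B. We keep the notation of Section~\ref{sec:coarea}, and $v_0$ is the constant from Theorem~\ref{thm:iso}.

\begin{prop}\label{prop:sob}
Suppose that $T\geq0$, and $v(s)\leq v_0$ for all $s>T$. Let $g=(G-T)_+$. Then
\[ \frac{n}{2\,n!}\int_T^\infty\Per(D_s)\,ds\geq\max\big\{S\Vert g\Vert_p,\ S'\Vert g\Vert_{p,1}\big\}. \]
\end{prop}
\begin{proof}
For $t>0$ define
\[ r(t)=v(T+t)^{1/n},\qquad\rho(t)=\frac{\theta}{\lct(D_{T+t})},\qquad y(t)=\frac{\Per(D_{T+t})}{\theta}, \]
and let $Z=\int_0^\infty y\,dt$. We apply Theorem~\ref{thm:iso} at rational $T+t$ and use continuity. For all but finitely many $t$ with $r(t)>0$ this gives
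\begin{equation}\label{eq:y}
\rho\leq r,\qquad y\geq\frac{r^n}{\max\{\rho,r/5\}}\geq r^{n-1}.
\end{equation}
Where $r$ vanishes, so do $\rho$ and $y$. Thus $Z\geq\int r^{n-1}dt=(n!)^{1/p}\Vert g\Vert_{p,1}$, which is the bound in the Lorentz norm.

The other bound is equivalent to
\begin{equation}\label{eq:goal}
n!\Vert g\Vert_p^p=\int_0^\infty pt^{p-1}r^n\,dt\leq\gamma Z^p,\qquad\text{where }\ \gamma=\frac{n^p\,n!}{\Pi}.
\end{equation}
Here we use that $\rho=\theta\max_E\ord_E(D_{T+t})/A(E)$ is convex, although $r$ need not be. It is also non-increasing, piecewise linear and eventually zero. So its inverse function, extended by zero, has the form $t(u)=\sum_jc_j(\epsilon_j-u)_+$ with $c_j,\epsilon_j>0$. Then
\[ Z_0:=\int_0^\infty\rho^{n-1}dt=\sum_jc_j\frac{\epsilon_j^n}{n}. \]
Since $\int_0^\infty(\epsilon-u)_+^p\,d(u^n)=\gamma(\epsilon^n/n)^p$, Minkowski's inequality gives
\[ \int_0^\infty pt^{p-1}\rho^n\,dt=\int_0^\infty t(u)^p\,d(u^n)\leq\gamma Z_0^p . \]
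Also $u^{n-1}(\epsilon-u)_+\leq p^{1-n}\epsilon^n/n$, so $t\rho^{n-1}\leq p^{1-n}Z_0$. As $r$ is non-increasing, we have $tr^{n-1}\leq Z$. Taking $(n-1)$-th roots,
\[ pt^{p-1}\rho\leq Z_0^{p-1},\qquad t^{p-1}r\leq Z^{p-1}. \]

Let $Z_1$ and $Z_2$ be the integrals of $y-\rho^{n-1}$ over the set $\{\rho\geq r/5\}$ and over its complement, so $Z=Z_0+Z_1+Z_2$. By \eqref{eq:y}, on the first set $r^n-\rho^n\leq\rho(y-\rho^{n-1})$, and on the second $r^n-\rho^n\leq\frac r4(y-\rho^{n-1})$. Therefore
\[ \int_0^\infty pt^{p-1}r^n\,dt\leq\gamma Z_0^p+Z_0^{p-1}Z_1+\frac p4Z^{p-1}Z_2 . \]
We claim that $\gamma\geq n/(n+1)$. Then $\gamma\geq1/p\geq p/4$, so the right hand side is at most
\[ \gamma(Z_0+Z_1)^p+\gamma Z^{p-1}Z_2\leq\gamma Z^p, \]
which proves \eqref{eq:goal}. For $n=2$ we have $\gamma=2/3$. For $n\geq3$ we have $\sum_{j=2}^{n+1}1/j\leq\log(1+2n/3)\leq\log n$, and so
\[ \gamma=\frac{n^p}{n+1}\prod_{j=2}^{n+1}\Big(1+\frac{p-1}{j}\Big)^{-1}\geq\frac{n^p}{n+1}\,n^{1-p}. \]
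This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take a reduced test-configuration with $\inf G=0$, and let $T=\inf\{s>0:v(s)\leq v_0\}$. We have $G-\overline G=g+\min\{G,T\}-\overline G$, where $g=(G-T)_+$. Since $v>v_0$ on $(0,T)$,
\[ \Vert\min\{G,T\}\Vert_{p,1}=\int_0^T(v/n!)^{1/p}\,ds\leq(n!/v_0)^{1/n}J. \]
The constant function $\overline G$ has norm $(n!/V)^{1/n}J$, which obeys the same bound. So Propositions \ref{prop:coarea} and \ref{prop:sob} give
\begin{equation}\label{eq:H}
\frac{H}{2\,n!}\geq S\Big(\Vert\chi\Vert_p-2(n!/v_0)^{1/n}J(\chi)\Big),
\end{equation}
and the same inequality with $S'$ and $\Vert\chi\Vert_{p,1}$. The inequality in Theorem B now follows from Lemmas \ref{lem:entropy}, \ref{lem:J} and \ref{lem:reduce}. We saw in Section~\ref{sec:ex} that the constants are sharp.
\end{proof}

\section{The best constant}\label{sec:best}
We now prove Theorem A. From here on $X$ is smooth, so $\theta=n$ and $S=S_n$. We write $\delta=\delta(X,L)$. By Lemma~\ref{lem:reduce} this can be computed using reduced test-configurations.

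\subsection{The completed space}
Let $(\cE,d_1)$ be the space of non-Archimedean potentials of finite energy for $(X,L)$, which is the completion of the space of normal test-configurations~\cite{BJ22,BJ21}. Each $\varphi\in\cE$ is a function on the Berkovich analytification of $X$, and it attains its supremum at the trivial valuation. It has a Monge-Amp\`ere probability measure $\mathrm{MA}(\varphi)$. Let $Q$ be $a_0/2$ times the non-Archimedean Mabuchi functional. It has the form
\[ Q(\varphi)=\frac{V}{2\,n!}\int A\,d\mathrm{MA}(\varphi)+\Psi(\varphi), \]
where $A$ is the log discrepancy and $\Psi$ collects the energy terms. For a reduced test-configuration with $\inf G=0$ we have $\sup\varphi=0$ and $Q=a_0\Fut$. In this case $\mathrm{MA}(\varphi)$ consists of atoms of mass $m_i/V$, at which $A=A_i$ and $\varphi=-f_i$. Fixing a K\"ahler form $\omega\in c_1(L)$, we will use the following results.

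\begin{itemize}
\item[(a)] (Boucksom-Jonsson~\cite{BJ22,BJ21}) Every probability measure supported on finitely many divisorial or trivial valuations is the Monge-Amp\`ere measure of an element of $\cE$. Let $I(\varphi,\psi)=\int(\varphi-\psi)\,d(\mathrm{MA}(\psi)-\mathrm{MA}(\varphi))$. If $\varphi_j$ is $d_1$-bounded, $\sup\varphi_j=\sup\psi_j=0$ and $I(\varphi_j,\psi_j)\to0$, then $d_1(\varphi_j,\psi_j)\to0$ and $\Psi(\varphi_j)-\Psi(\psi_j)\to0$.

\item[(b)] (\cite{BBJ,Li22} and \cite[Theorem C]{BJ25}) The space $\cE$ embeds isometrically into the space of finite energy geodesic rays $u_t$ of $\omega$-psh functions with $u_0=0$. On the image, the slope at infinity of the K-energy is $2Q/a_0$. On all other rays it is $+\infty$.

\item[(c)] (\cite{BBEGZ,BDL17}) Since the K-energy is convex and lower semicontinuous, and sets of bounded distance and K-energy are relatively compact, a sequence of such rays with bounded speeds and with slopes tending to $c\in\mathbf{R}$ has a subsequence converging in $d_1$ at each time to a ray with slope at most $c$.

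\item[(d)] (\cite{His} and \cite[Theorem 3.1]{DL}) For the ray of a test-configuration, $-\dot u_0$ has the same distribution with respect to $\omega^n/n!$ as $G$ has with respect to $\mu$. For any two rays, $\int_X|\dot u_0-\dot u_0'|\,\omega^n\leq Vd_1(u_1,u_1')$.

\item[(e)] (Trusiani~\cite[Corollary A]{Tru}) Every $\varphi\in\cE$ is a limit of normal test-configurations $\varphi_j$ with $Q(\varphi_j)\to Q(\varphi)$.
\end{itemize}

For $\varphi\in\cE$ we write $G_\varphi=-\dot u_0\in L^1(X,\omega^n/n!)$, and we let $\Vert\varphi\Vert_q$ be the $L^q$ norm of $G_\varphi$ minus its average. By (d) this extends the norms of test-configurations. The map $\varphi\mapsto G_\varphi$ is Lipschitz, because the distance between two rays is convex in time. Every normal test-configuration is a rescaling of a reduced one. So by (e) and Fatou's lemma, any inequality $Q\geq c\Vert\cdot\Vert_p+c'\Vert\cdot\Vert_1$ with $c\geq0$ extends from reduced test-configurations to $\cE$.

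\subsection{Proof of Theorem A}
For (1), the results of \cite{BDL20,BHJ19} give $\Fut\geq c\Vert\cdot\Vert_1$ on reduced test-configurations, with $c>0$. Combining this with Theorem B gives $\delta>0$. The upper bound, and the cases of strict inequality in (2), are Lemma~\ref{lem:upper}.

For (3), let $L\equiv mK_X$, and choose an integer $\lambda_n>4nS_n(n!/v_n)^{1/n}$. The Seshadri constants of $L$ are at least $m\lambda_n$, so we can take $v_0=v_n(m\lambda_n)^n$. Then \eqref{eq:H} and Lemma~\ref{lem:entropy} give
\[ a_0\Fut(\chi)\geq S_n\Vert\chi\Vert_p+\frac1m\Big(\frac1{2n}-\frac{2S_n(n!/v_n)^{1/n}}{\lambda_n}\Big)J(\chi)\geq S_n\Vert\chi\Vert_p+c\Vert\chi\Vert_1 \]
for reduced test-configurations, with $c>0$. The resulting inequality extends to filtrations and to $\cE$. So $\delta=S_n$, and the infimum is not attained.

It remains to find a minimizer when $0<\delta<S_n$. We know that $Q\geq\delta\Vert\cdot\Vert_p$ on $\cE$. Choose $\varphi_j\in\cE$, rescalings of reduced test-configurations, with
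\[ \sup\varphi_j=0,\qquad\Vert\varphi_j\Vert_p\to1,\qquad Q(\varphi_j)\to\delta. \]
Rescaling multiplies $G$, $A_i$, $f_i$ and $Q$ by the same factor and preserves the $m_i$. So Lemma~\ref{lem:entropy}, with $Q$ in place of $a_0\Fut$, and Propositions \ref{prop:coarea} and \ref{prop:sob} apply to $\varphi_j$. We omit the index $j$ from $m_i,A_i,f_i$ and $v$. By Lemmas \ref{lem:J} and \ref{lem:entropy}, both $J$ and $H$ are bounded along the sequence. In particular $\varphi_j$ is $d_1$-bounded, and $v(T)\leq C/T$ uniformly in $j$.

By (b), (c) and (d), after passing to a subsequence there is a $\varphi\in\cE$ with $Q(\varphi)\leq\delta$, such that $G_j=G_{\varphi_j}$ converges to $G_\varphi$ in $L^1$ and almost everywhere. Let $a=\Vert\varphi\Vert_p$. The Brezis-Lieb lemma~\cite{BL} gives
\[ \Vert G_j-G_\varphi\Vert_p\to b,\qquad\text{where }\ a^p+b^p=1. \]
It is enough to show that $b=0$.

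We first show that a loss of norm forces entropy to escape to infinity. For fixed $T$, the functions $\min\{G_j,T\}$ converge in $L^p$. So the same lemma gives $\liminf_j\Vert(G_j-T)_+\Vert_p\geq b$. If $T$ is large then $v(T)\leq v_0$, and Propositions \ref{prop:coarea} and \ref{prop:sob} give
\[ \frac1{2\,n!}\sum_{A_i>\Lambda}m_iA_i\geq S_n\Vert(G_j-T)_+\Vert_p-\frac{C\Lambda}{T}. \]
Letting $j\to\infty$ and then $T\to\infty$, the lower limit of the left side is at least $S_nb$ for every $\Lambda$. We can therefore choose $\Lambda_j\to\infty$ so slowly that
\begin{equation}\label{eq:escape}
\liminf_{j\to\infty}\frac1{2\,n!}\sum_{A_i>\Lambda_j}m_iA_i\geq S_nb .
\end{equation}

Next we remove this entropy. Move the atoms of $\mathrm{MA}(\varphi_j)$ with $A_i>\Lambda_j$ to the trivial valuation, where $A=0$. By (a), the resulting measure is $\mathrm{MA}(\psi_j)$ for some $\psi_j\in\cE$ with $\sup\psi_j=0$. Both potentials vanish at the trivial valuation, and $\psi_j\leq0$. Using the bound on $f_i$ in Proposition~\ref{prop:coarea} and the bound on $\lct$ in Theorem~\ref{thm:iso}, we get for large $T$
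\[ V\,I(\varphi_j,\psi_j)\leq\sum_{A_i>\Lambda_j}m_if_i\leq H\Big(\frac{T}{\Lambda_j}+\frac{v(T)^{1/n}}{n}\Big). \]
Letting $j\to\infty$ and then $T\to\infty$, we see that $I(\varphi_j,\psi_j)\to0$. By (a) it follows that $G_{\psi_j}\to G_\varphi$ in $L^1$, and $\Psi(\varphi_j)-\Psi(\psi_j)\to0$. Fatou's lemma and \eqref{eq:escape} now give
\[ \delta a\leq\liminf_{j\to\infty}\delta\Vert\psi_j\Vert_p\leq\limsup_{j\to\infty}Q(\psi_j)\leq\delta-S_nb . \]
Since $a+b\geq1$, we get $S_nb\leq\delta b$, and so $b=0$. Thus $\Vert\varphi\Vert_p=1$ and $Q(\varphi)=\delta$. \qed

\section{Manifolds with automorphisms}\label{sec:aut}
When there are automorphisms, a filtration should be measured by its distance from the product configurations. Let $\xi$ be a rational one-parameter subgroup of $\mathrm{Aut}(X,L)$. For $f\in R_k$ let $\wt_\xi(f)$ be the largest $\xi$-weight occurring in $f$, and let $\mathrm{in}(f)$ be the corresponding component. For any filtration $\chi$, invariant or not, we define a filtration $\chi_\xi$ with rational weights by
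\[ F_s^\xi R_k=\mathrm{span}\{\mathrm{in}(f)\,:\,\wt(f)-\wt_\xi(f)\leq s\}. \]
This is the twist by $\xi$ of the specialization considered by Codogni-Stoppa~\cite{CS}. It is multiplicative because $R$ is a domain. If $\{h_a\}$ is a basis of $R_k$ compatible with both $\wt$ and $\wt_\xi$, then $\{\mathrm{in}(h_a)\}$ is a basis compatible with $\chi_\xi$, with weights
\[ \lambda_a=\wt(h_a)-\wt_\xi(h_a). \]
We write $G_\xi$ for the convex transform of $\chi_\xi$.

\begin{thm}\label{thm:aut}
If the manifold $X$ has a cscK metric in $c_1(L)$, then there is a $c>0$ such that every filtration satisfies
\[ \Fut(\chi)\geq c\,\inf_\xi\Vert\chi_\xi\Vert_{p,1}. \]
\end{thm}
\begin{proof}
If the weights of $\chi'$ exceed those of $\chi$ by between $0$ and $Nk$ in divisible degrees $k$, then $0\leq G'_\xi-G_\xi\leq N$. The integral of this difference is that of $G'-G$. By H\"older's inequality,
\[ \Vert G'_\xi-G_\xi\Vert_{p,1}\leq N^{1/n}\Vert G'-G\Vert_1^{1/p} \]
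for all $\xi$. So as in Lemma~\ref{lem:reduce}, we can assume that $\chi$ is a reduced test-configuration $(\cX,\cL)$.

By \cite[Theorem A]{BJ25}, its Futaki invariant is at least a fixed positive multiple of its $d_1$-distance from the real product configurations. The rational ones are dense among these, and the distance to the one given by $\xi$ is $a_0^{-1}\int|G_\xi|\,d\mu$, by~\cite{BJ21}. Hence $\inf_\xi\Vert\chi_\xi\Vert_1\leq C\Fut(\chi)$. It is therefore enough to prove that
\begin{equation}\label{eq:twisted}
\Vert\chi_\xi\Vert_{p,1}\leq C\big(\Fut(\chi)+J(\chi_\xi)\big),
\end{equation}
with $C$ independent of $\chi$ and $\xi$. After a base change we can assume that $\xi$ is integral.

We change the trivialization of $\cX$ over $\mathbf{C}^*$, multiplying the $\xi$-weight $j$ part of $R$ by $\tau^{-j}$. The elements $\tau^{\wt_\xi(h_a)}h_a$ become a $\mathbf{C}[\tau]$-basis $\widetilde h_a$ of $R_k[\tau]$, with $\widetilde h_a|_{\tau=0}=\mathrm{in}(h_a)$. The sections $\tau^{\lambda_a}\widetilde h_a$ form a basis of $H^0(\cX,\cL^k)$. Define the compactification, and $\cD,f_i,A_i,H$, using the new trivialization. We shift $\cL$ so that $\cD$ does not contain the strict transform of $X\times\{0\}$. Then $\cD\geq0$ by the negativity lemma, and $\min_a\lambda_a=0$ by global generation, so $\inf G_\xi=0$.

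The direct image of $\cL^k$ on $\mathbf{P}^1$ has degree $-\sum\lambda_a$. So the Riemann-Roch computation giving \eqref{eq:intersection} now holds with $J=J(\chi_\xi)$, and with $\Fut(\chi)-\Fut(\xi)$ in place of $\Fut$. The classical Futaki invariant $\Fut(\xi)$ vanishes, so the proof of Lemma~\ref{lem:entropy} gives
\begin{equation}\label{eq:Htw}
H\leq2V\Fut(\chi)+CJ(\chi_\xi).
\end{equation}

For $s>0$ put $v(s)=n!\,\mu\{G_\xi>s\}$ and $m(s)=\sum_{f_i>s}m_i$. If $\lambda_a>ks$, then the section $\tau^{\lambda_a}\widetilde h_a$ of $\cL^k$ vanishes on every $E_i$ with $f_i\leq s$. These sections are linearly independent on the reduced central fiber, so there are at most $\sum_{f_i>s}h^0(E_i,\cL^k)$ of them. Thus $v(s)\leq m(s)$.

The remaining $\widetilde h_a$ generate an ideal on $X\times\mathbf{C}$ whose order along $E_i$ is at least $k(f_i-s)$. Its restriction to $X\times\{0\}$ is the base ideal $\fb$ of $F^\xi_{ks}R_k$. Put $D=\frac1k\dv\fb$. Inversion of adjunction \cite[Theorem 5.50]{KM} gives $f_i-s\leq A_i/\lct(D)$. We have $1/\lct(D)\leq Cv(D)^{1/n}$. For $v(D)\leq v_0$ this is Theorem~\ref{thm:iso}, and otherwise it holds because $\lct(D)$ is at least the global log canonical threshold of $L$, which is positive. Letting $k\to\infty$ and using \eqref{eq:fujita}, we get
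\[ f_i-s\leq CA_i\,m(s)^{1/n}. \]

Divide $(0,V)$ into intervals of lengths $m_i$, in order of decreasing $f_i$. We can then view the $f_i$ and $A_i$ as step functions $f(u)$ and $A(u)$, and we set $f(u)=0$ for $u>V$. Letting $s$ decrease to $f(2u)$ gives
\[ f(u)-f(2u)\leq CA(u)(2u)^{1/n}. \]
For almost every $u$, the left side is the length of $\{s>0:u<m(s)\leq2u\}$. So by Fubini's theorem,
\[ CH\geq\int_0^\infty\!\int_{m(s)/2}^{m(s)}(2u)^{-1/n}\,du\,ds\geq\frac14\int_0^\infty m(s)^{1/p}\,ds\geq\frac14\Vert G_\xi\Vert_{p,1}. \]
Together with \eqref{eq:Htw}, this proves \eqref{eq:twisted}.
\end{proof}

\end{document}
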